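\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem}
\newtheorem*{corA}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\cl}[1]{\langle#1\rangle}
\newcommand{\Real}{\mathbb R}
\newcommand{\Int}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\C}{\mathrm C}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\rc}{rc}
\DeclareMathOperator{\Wid}{Widim}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Comparison radius and $\mathcal Z$-stability of $\mathrm{C}(X)\rtimes\mathbb R^d$}
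\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Real^d$ act freely and minimally on a compact metrizable space $X$ of arbitrary dimension. It is shown that the radius of comparison of $\C(X)\rtimes\Real^d$ equals $\frac12\mdim(X,\Real^d)$, where $\mdim$ is the mean dimension. This is the Phillips--Toms formula in continuous time. In particular, $\C(X)\rtimes\Real^d$ absorbs the Jiang--Su algebra if and only if $\mdim(X,\Real^d)=0$. No global cross-section is assumed, so the algebra may be stably projectionless.
\end{abstract}

\maketitle

\section{Introduction}

A free ergodic flow on a probability space is built under a function from a single transformation (\cite{Ambrose}), and its von Neumann algebra is the hyperfinite II$_\infty$-factor. So, at the level of von Neumann algebras, continuous time adds nothing to discrete time.

Now let $\Real^d$ act freely and minimally on a compact metrizable space $X$. The C*-algebra $\C(X)\rtimes\Real^d$ is simple, separable and nuclear, and it satisfies the UCT. Whether it is classifiable therefore depends on whether it absorbs the Jiang--Su algebra $\mathcal Z$. Here there is no general reduction to discrete time. The action need not have a global cross-section, and the algebra need not contain a non-zero projection, as horocycle flows show (\cite{Connes}).

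For discrete groups, the relevant invariant is the mean dimension of \cite{LW}. The algebra of a minimal homeomorphism of an infinite space is $\mathcal Z$-stable if the space is finite dimensional (\cite{TW}) or the mean dimension is zero (\cite{EN}), but not in general (\cite{GK}). Phillips and Toms conjectured that the radius of comparison is half of the mean dimension. For $\Int^d$, Niu proved the upper bound in \cite{Niu-URP} and \cite{Niu-Zd}, and the $\mathcal Z$-stability in mean dimension zero in \cite{Niu-Z}. The equality for $\Int$ was obtained recently in \cite{OAI-rc}; see also \cite{EN-rc}.

For continuous groups, Hirshberg, Szab\'o, Winter and Wu (\cite{HSWW}) proved finite nuclear dimension for free flows, and Enstad, Favre and Raum (\cite{EFR}) extended this to connected Lie groups of polynomial growth. Both results require $\dim X<\infty$. To the best of our knowledge, neither inequality of the Phillips--Toms formula, and neither implication between zero mean dimension and $\mathcal Z$-stability, was known for flows on general spaces. This note settles these questions for every $\Real^d$.

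Each invariant probability measure $\mu$ induces a trace $\tau_\mu$ on the crossed product, with rank function $\dd_\mu(a)=\lim_n\tau_\mu(a^{1/n})$. These traces provide the normalization which the unit provides in the discrete case.

\begin{defn}\label{defn-rc}
The radius of comparison $\rc(\C(X)\rtimes\Real^d)\in[0,\infty]$ is the infimum of the numbers $r\geq0$ such that positive elements $a,b$ of the stabilization of $\C(X)\rtimes\Real^d$ satisfy $a\precsim b$ whenever
$$\dd_\mu(a)+r<\dd_\mu(b)\quad\text{for all invariant probability measures $\mu$.}$$
\end{defn}

\begin{thmA}[Theorems \ref{upper} and \ref{lower}]
For every free and minimal action of $\Real^d$ on a compact metrizable space $X$,
$$\rc(\C(X)\rtimes\Real^d)=\frac12\mdim(X,\Real^d).$$
The value $\infty$ is allowed.
\end{thmA}

Combined with the recent solution of the Toms--Winter conjecture, this determines which of these algebras are classifiable:

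\begin{corA}[Corollary \ref{Z-stable}]
For such an action, the following are equivalent:
\begin{itemize}
\item $\mdim(X,\Real^d)=0$;
\item $\C(X)\rtimes\Real^d$ is $\mathcal Z$-stable;
\item $\C(X)\rtimes\Real^d$ has finite nuclear dimension.
\end{itemize}
These conditions hold if the action is uniquely ergodic or has finite topological entropy.
\end{corA}

The method comes from \cite{Niu-Z} and \cite{Niu-URP}. One cuts an element down to Rokhlin towers, where mean dimension reduces the problem to a finite-dimensional one, and the part outside the towers is dominated by an arbitrary non-zero element. Section \ref{towers} carries this out in continuous time, using weighted Voronoi cells as \cite{GLT} and \cite{Niu-Zd} do for $\Int^d$. The upper bound follows in Section \ref{sec-upper}.

For the lower bound (Section \ref{sec-lower}), one applies general position along the towers, as in Section 5 of \cite{Niu-Z}, but to matrix-valued functions. Degenerate matrices have quadratic codimension, so comparison on a tower of volume $V$ holds up to an error of rank $O(\sqrt V)$, whatever the mean dimension is. (Quadratic dimension growth is also the threshold in the recent work \cite{KT} on uniform property $\Gamma$; see \cite{Vaccaro} as well.) Errors this small can be transferred between dynamical systems. In this way comparison passes from $\C(X)\rtimes\Real^d$ to the algebra of an auxiliary minimal homeomorphism, to which \cite{OAI-rc} applies. The topological obstruction to comparison is thus the one of \cite{OAI-rc}, and it is not reproved here.

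\section{Notation and preliminaries}

\subsection{Topological dynamical systems}

Throughout, $(Y,\Real^d)$ is a free and minimal action on a compact metric space $(Y,\rho)$, written $(y,t)\mapsto y+t$. The letter $\mu$ denotes an invariant probability measure. Put
$$Q_\ell=(0,\ell)^d\quad\text{and}\quad\rho_\ell(y,y')=\sup_{t\in Q_\ell}\rho(y+t,y'+t).$$

\begin{defn}[see \cite{LW}]
Let $\Wid_\eta(Y,\rho_\ell)$ be the least order (multiplicity minus one) of a finite open cover of $Y$ by sets of $\rho_\ell$-diameter at most $\eta$. Then
$$\mdim(Y,\Real^d)=\sup_{\eta>0}\lim_{\ell\to\infty}\ell^{-d}\Wid_\eta(Y,\rho_\ell).$$
For each $\eta$, the limit exists and is finite by subadditivity. The mean dimension of a homeomorphism is defined in the same way, using integer times.
\end{defn}

\begin{defn}
For $S\subseteq Y$, put $S(y)=\{v\in\Real^d:y+v\in S\}$. The set $S$ is $\ell$-separated if for each $y$ the cubes $v+Q_\ell$, $v\in S(y)$, are disjoint. A section is a locally compact set $S$ which is $\ell$-separated for some $\ell>0$ and for which the action map $S\times\Real^d\to Y$ is a local homeomorphism.
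\end{defn}

The next lemma is classical.

\begin{lem}\label{sections}
For each $\ell$, every $y_0\in Y$ lies in an $\ell$-separated section.
\end{lem}

\begin{proof}
Convolutions of continuous functions with test functions span a dense translation invariant subspace of $\C(Y)$. If their orbital gradients at $y_0$ were all orthogonal to some $v\neq0$, they would all be constant on $y_0+\Real v$, contrary to freeness. So there is $F:Y\to\Real^d$ with $F(y_0)=0$ whose orbital derivative is continuous on $Y$ and invertible at $y_0$. By the implicit function theorem, a small open neighbourhood of $y_0$ in $F^{-1}(0)$ is a section. By freeness and compactness, it is $\ell$-separated once it is small enough.
\end{proof}

\subsection{Crossed product C*-algebras}

Put $H=L^2(\Real^d,\ell^2)$, let $\K$ be the compact operators on $H$, and let $(U_v\xi)(s)=\xi(s-v)$. A projection of rank $n$ in $\K$ is denoted by $1_n$. A kernel is a function $k\in\C_c(Y\times\Real^d,\mathrm M_n)$ for some $n$. It acts on $H$ by
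$$(\pi_y(k)\xi)(s)=\int k(y+s,t-s)\xi(t)\,dt,\quad y\in Y,$$
and it has propagation less than $R$ if it is supported in $\{|t|<R\}$. The completion of the *-algebra of kernels in the norm $\sup_y\norm{\pi_y(\cdot)}$ is the stabilization of $\C(Y)\rtimes\Real^d$, denoted by $A_Y$. One has $\pi_y=U_v\pi_{y+v}(\cdot)U_v^*$. A function $g\in\C(Y)$ is a multiplier of $A_Y$, acting in $\pi_y$ by $s\mapsto g(y+s)$. The algebra $A_Y$ is simple, and it is non-elementary since it contains $\C^*(\Real^d)$.

For $a\in A_Y$, define $a_\ell\in\C(Y,\K)$ by $a_\ell(y)=1_{Q_\ell}\pi_y(a)1_{Q_\ell}$. Approximating $a$ by a kernel and using the Schur test, one finds for each $\eps>0$ an $\eta>0$, independent of $\ell$, such that
\begin{equation}\label{equi}
\rho_\ell(y,y')\leq\eta\quad\Longrightarrow\quad\norm{a_\ell(y)-a_\ell(y')}<\eps.
\end{equation}

The trace associated with $\mu$ is $\tau_\mu(a)=\ell^{-d}\int\Tr a_\ell(y)\,d\mu(y)$, for $a\geq0$ and any $\ell$. Since the action is free, every densely defined lower semicontinuous trace is a multiple of some $\tau_\mu$. (This is the usual correspondence between traces and invariant transverse measures of a principal groupoid; see \cite{Connes}.) Hence the radius of comparison is zero exactly when $A_Y$ has strict comparison.

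\subsection{Cuntz comparison}

For positive elements, $a\precsim b$ means that $x_n^*bx_n\to a$ for some $(x_n)$, and $[a]$ denotes the class in the Cuntz semigroup. If $x$ is self-adjoint and $b\geq0$, then
\begin{equation}\label{cut}
x\leq b+\eps\quad\Longrightarrow\quad(x-\eps)_+\precsim b,
\end{equation}
as one sees by conjugating with $(x-\eps)_+$. In particular, $\norm{a-a'}\leq\eps$ implies $(a-s-\eps)_+\precsim(a'-s)_+$ for $s\geq0$. The following results will be quoted.

\begin{thm}\label{quoted}
\hfill
\begin{enumerate}
\item \textup{(Theorem 4.6 of \cite{Toms})} Let $Z$ be a compact metrizable space of dimension at most $D$. If $\alpha,\beta\in\mathrm M_n(\C(Z))^+$ satisfy $\rank\alpha(z)+D/2\leq\rank\beta(z)$ for all $z$, then $\alpha\precsim\beta$.
\item \textup{(\cite{OAI-rc})} Let $\sigma$ be a minimal homeomorphism of an infinite compact metrizable space $Z$. The radius of comparison of $\C(Z)\rtimes_\sigma\Int$, defined using tracial states, is $\frac12\mdim(Z,\sigma)$.
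\item \textup{(\cite{AL}, and Proposition 4.2 of \cite{RW})} The algebra in \textup{(2)} has stable rank one. Hence, for positive matrices $a,b$ and a projection $p$ over it, $a\oplus p\precsim b\oplus p$ implies $a\precsim b$.
\item \textup{(\cite{EHSSTW} with \cite{Thiel}; see also \cite{OAI-TW})} For a simple, separable, nuclear, non-elementary C*-algebra, strict comparison, $\mathcal Z$-stability, and finite nuclear dimension are equivalent.
\end{enumerate}
\end{thm}

Ranks can be computed on large cubes, by the following form of Szeg\H o's theorem.

\begin{lem}\label{szego}
Let $a\in A_Y^+$ and $0<\alpha<\beta$. Then $\sup_\mu\dd_\mu((a-\alpha)_+)<\infty$. Suppose that $\ell_n\to\infty$ and $\ell_n^{-d}\int_{Q_{\ell_n}}\delta_{y_n+t}\,dt\to\mu$, and put $N_n(s)=\ell_n^{-d}\rank(a_{\ell_n}(y_n)-s)_+$. Then
$$\limsup_nN_n(\beta)\leq\dd_\mu((a-\alpha)_+)\quad\text{and}\quad\dd_\mu((a-\beta)_+)\leq\liminf_nN_n(\alpha).$$
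\end{lem}

\begin{proof}
By \eqref{cut}, one may assume that $a$ is a positive kernel. Then $\tau_\mu(a^2)$ and $\ell^{-d}\Tr a_\ell(y)^2$ are uniformly bounded, which gives the first claim. For $j\geq2$, uniformly in $y$,
$$\Tr a_\ell(y)^j=\int_{Q_\ell}\Tr a^j(y+s,0)\,ds+O(\ell^{d-1}),$$
while $\tau_\mu(a^j)=\int\Tr a^j(y,0)\,d\mu$. Thus $\ell_n^{-d}\Tr f(a_{\ell_n}(y_n))\to\tau_\mu(f(a))$ if $f(t)=t^2g(t)$ with $g$ a polynomial. By the uniform bound, the same holds for continuous $g$. Now take $f$ with $1_{[\beta,\infty)}\leq f\leq1_{(\alpha,\infty)}$.
\end{proof}

\section{Rokhlin towers and the Cuntz semigroup of $\C(Y)\rtimes\Real^d$}\label{towers}

Let $S$ be a section. Say that $f\in\C_c(S,\K)$ is localized if $f=1_Bf1_B$ for some ball $B\subseteq\Real^d$. For such $f$, define $P_S(f)\in A_Y$ by
$$\pi_y(P_S(f))=\sum_{v\in S(y)}U_vf(y+v)U_v^*.$$
Indeed, the norm of this sum is at most $\norm f$ times a constant depending on $B$ and $S$. If $f=\varphi\,\xi\zeta^*$ with $\varphi\in\C_c(S)$ and $\xi,\zeta\in\C_c(\Real^d,\mathbb C^n)$, the sum is given by the kernel $\sum_v\varphi(y+v)\xi(-v)\zeta(t-v)^*$. The general case follows by approximation.

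If $S$ is $\ell$-separated, fix an isometry $J:H\to L^2(Q_\ell,\ell^2)$. Then $\iota_S(f)=P_S(JfJ^*)$ extends to a homomorphism $\C_0(S,\K)\to A_Y$. Write $\cl f_S=[\iota_S(f)]$ for $f\geq0$. By part (1) of the next lemma, this class does not depend on $J$. Since $S(y)$ has upper density at most $\ell^{-d}$,
\begin{equation}\label{rank-bound}
\dd_\mu(\iota_S(f))\leq\ell^{-d}\sup_z\rank f(z).
\end{equation}

\begin{lem}\label{periodize}
\hfill
\begin{enumerate}
\item If $f\geq0$ is localized, then $[P_S(f)]\leq\cl f_S$. Equality holds if, for each $y$, the summands of $\pi_y(P_S(f))$ are mutually orthogonal.
\item Let $S$ be $m\ell$-separated, and let $F$ be a translate of $\ell\{0,\dots,m-1\}^d$. Then $S+F$ is an $\ell$-separated section, and $\cl f_{S+F}=\cl{\bigoplus_{w\in F}f(\cdot+w)}_S$ for $f\in\C_c(S+F,\K)^+$.
\item For $b\in A_Y^+$ and $\delta>0$, there is $R$ such that $\cl{\varphi(b_\ell-\delta)_+}_S\leq[b]$ for every $\ell$, every $(\ell+R)$-separated section $S$, and every $\varphi\in\C_c(S)^+$.
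\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $x=P_S(Jf^{1/2})=\iota_S(f^{1/4})P_S(Jf^{1/4})$. Then $x^*x=P_S(f)$ and $xx^*\precsim\iota_S(f)$. In the orthogonal case, $xx^*=\iota_S(f)$.

(2) Apply (1) to $\iota_{S+F}(f)=P_S(\sum_wU_wJf(\cdot+w)J^*U_w^*)$.

(3) Pick a self-adjoint kernel $b'$ with $\norm{b-b'}<\delta/3$, and let $R$ exceed its propagation. Put $f=\varphi(b_\ell-\delta)_+$ and $x=P_S(f)$. Then $xb'x=P_S(fb'_\ell f)\geq\frac{2\delta}3x^2$, so $xbx\geq\frac\delta3x^2$. Thus $\cl f_S=[x]\leq[b]$.
\end{proof}

The next lemma produces disjoint cubes which cover the orbits after being displaced and enlarged. With $\lambda$ near $1$ it gives Rokhlin towers, and with $\lambda=\frac12$ it controls their complement.

\begin{lem}\label{voronoi}
Let $0<\lambda<1$ and $s>0$. There are a $\lambda s$-separated section $S$, a compact set $S_0\subseteq S$, and a bounded locally constant map $\Delta:S\to\Real^d$ such that
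\begin{equation}\label{covering}
\Real^d=\bigcup_{v\in S_0(y)}\big(v+\Delta(y+v)+\overline{Q_s}\big),\quad y\in Y.
\end{equation}
In particular, $S_0(y)$ has lower density at least $s^{-d}$, uniformly in $y$.
\end{lem}

\begin{proof}
Pick $M\geq1$ with $(1-\lambda)M>1+2s\sqrt d$, an $M$-separated section $\Sigma$, and $\psi\in\C_c(\Sigma,[0,1])$ equal to $1$ on a non-empty open set. By minimality, there is $L$ such that each $\Sigma(y)$ contains a point $v$ with $|v|\leq L$ and $\psi(y+v)=1$. For $(z,t)\in\Sigma\times\Real^d$ and $y\in Y$, put
$$p(z,t)=|t|^2+(L^2+2)(1-\psi(z)),\quad m(y)=\min\{p(z,t):z+t=y\}\leq L^2.$$
The function $m$ is upper semicontinuous because $\Sigma\times\Real^d\to Y$ is open, and lower semicontinuous because $\{p\leq L^2+1\}$ is compact. Hence
$$W=\{(z,t):p(z,t)=m(z+t)\}$$
is compact and maps onto $Y$, and
$$V=\{(z,t):p(z,t)<m(z+t)+1\}$$
is a relatively compact open neighbourhood of $W$.

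Suppose that $(y+v,t),(y+v',t')\in V$ with $v\neq v'$. Put $x=v+t$ and $x'=v'+t'$. Adding the inequalities
$$p(y+v,x-v)<p(y+v',x-v')+1,\quad p(y+v',x'-v')<p(y+v,x'-v)+1$$
gives $(x-x')\cdot(v-v')>-1$. Taking the component along $v-v'$, one obtains
\begin{equation}\label{apart}
|(v+\lambda t)-(v'+\lambda t')|=|\lambda(x-x')+(1-\lambda)(v-v')|>(1-\lambda)M-1>2s\sqrt d.
\end{equation}

Let $O$ be the open set of pairs $(z,w)\in\Sigma\times s\Int^d$ such that $\{z\}\times(w+\overline{Q_s})$ meets $V$. Let $O_0\subseteq O$ be the compact set defined in the same way from $W$. For fixed $y$, the cubes
$$v+\lambda w+Q_{\lambda s},\quad(y+v,w)\in O,$$
are disjoint: those with the same $v$ belong to one grid, and the others are disjoint by \eqref{apart}. So the local homeomorphism $O\times Q_{\lambda s}\to Y$, $(z,w,t)\mapsto z+\lambda w+t$, is injective. Therefore $(z,w)\mapsto z+\lambda w$ identifies $O$ with a $\lambda s$-separated section $S$. Let $S_0$ be the image of $O_0$, and put $\Delta(z+\lambda w)=(1-\lambda)w$. Then \eqref{covering} holds because $W$ maps onto $Y$.
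\end{proof}

\begin{defn}
An $(\ell,R,\kappa)$-tower is a pair $(S,\varphi)$, where $S$ is an $(\ell+R)$-separated section and $\varphi\in\C_c(S,[0,1])$, such that for all sufficiently large $N$,
$$|\{v\in S(y)\cap Q_N:\varphi(y+v)=1\}|>(1-\kappa)(N/\ell)^d,\quad y\in Y.$$
\end{defn}

Given $R\geq0$ and $\kappa>0$, such towers exist for all large $\ell$: apply Lemma \ref{voronoi} with $\lambda$ near $1$ and $\lambda s=\ell+R$.

The following lemma takes the place of the Cuntz comparison of open sets in \cite{Niu-URP}.

\begin{lem}\label{remainder}
Let $k$ be a kernel, $\eps>0$, and $c\in A_Y^+\setminus\{0\}$. There is $\kappa>0$ with the following property. Let $g\in\C(Y,[0,1])$, and suppose that for all large $N$ and all $y$, the points of $Q_N$ within distance $1$ of $\{t:g(y+t)\neq0\}$ form a set of volume at most $\kappa N^d$. Then $k^*gk\leq x+\eps$ for some positive $x\precsim c$.
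\end{lem}

\begin{proof}
First, we show that there is an integer $L$ such that
\begin{equation}\label{target}
\cl{\psi1_{m^d}}_S\leq[c]\quad\text{if $S$ is an $mL$-separated section and $\psi\in\C_c(S)^+$.}
\end{equation}
Choose $y_0$, $\ell$, and $\delta>0$ with $(c_\ell(y_0)-\delta)_+\neq0$. By Lemmas \ref{sections} and \ref{periodize}(3), there are a $1$-separated section $\Sigma$ and a non-zero $\varphi\in\C_c(\Sigma)^+$, supported near $y_0$, with $\cl{\varphi1_1}_\Sigma\leq[c]$. Let $q$ be the projection onto the vector $1_{Q_1}\otimes e_1$, and put $c'=P_\Sigma(\varphi q)\precsim c$. By minimality, if $\ell'$ is large and $\xi=1_{Q_{\ell'}}\otimes e_1$, then $(c'_{\ell'}(y)\xi,\xi)>0$ for all $y$. Hence $1_1\precsim(c'_{\ell'}-\delta')_+$ in $\C(Y,\K)$ for some $\delta'>0$. Lemma \ref{periodize}(3) now gives \eqref{target} for $m=1$, and Lemma \ref{periodize}(2) gives it for all $m$.

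Let $k$ take values in $\mathrm M_n$. For $\xi\in H$, write $F=\pi_y(k)\xi$ and
$$\omega(s)=\sup\{|F(s)-F(s')|:|s-s'|\leq\eta\sqrt d\}.$$
By the uniform continuity of $k$ and Young's inequality, there is $\eta\leq1/\sqrt d$, the reciprocal of an integer, such that $2\int\omega^2\leq\eps\norm\xi^2$ for all $y$ and $\xi$. Put $\kappa=(\eta/2L)^d/n$.

Given $g$, choose $m$ so large that the hypothesis holds for $N=2mL$. Apply Lemma \ref{voronoi} with $\lambda=\frac12$ and $s=N$, and pick $\psi\in\C_c(S,[0,1])$ equal to $1$ on $S_0$. Divide $Q_N$ into cubes $I$ of side $\eta$. For a cube $I$, let $E_I$ be the projection onto the constant $\mathbb C^n$-valued functions on $I$. Define
$$\gamma_I(z)=\max_{t\in\overline I}g(z+\Delta(z)+t),\quad f(z)=\psi(z)\sum_I\gamma_I(z)E_{\Delta(z)+I},\quad z\in S.$$
By \eqref{covering}, almost every $s\in\Real^d$ lies in a cube $I'=v+\Delta(y+v)+I$ with $v\in S_0(y)$, and then
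$$g(y+s)|F(s)|^2\leq2\gamma_I(y+v)|(E_{I'}F)(s)|^2+2\omega(s)^2.$$
Integrating gives $k^*gk\leq x+\eps$, where $x=2k^*P_S(f)k$. By Lemma \ref{periodize}(1), $[x]\leq\cl f_S$.

The element $f$ is equivalent to $\psi\,\mathrm{diag}(\gamma_i)$, where each $\gamma_I$ is listed $n$ times. At each point, at most $n\kappa(N/\eta)^d=m^d$ of the $\gamma_i$ are non-zero. Pick vectors $u_i\in\mathbb C^{m^d}$ such that any $m^d$ or fewer of them are linearly independent, and put $T=\sum_i\gamma_i^{1/2}u_ie_i^*$. Then $T^*T$ dominates a positive multiple of $\mathrm{diag}(\gamma_i)$. Thus $f\precsim\psi1_{m^d}$, and $x\precsim c$ by \eqref{target}.
\end{proof}

\begin{prop}\label{cut-down}
Let $a,c\in A_Y^+$ with $c\neq0$, and let $\eps>0$. There is $\kappa>0$ such that, for all large $\ell$ and every $(\ell,0,\kappa)$-tower $(S,\varphi)$,
$$[(a-2\eps)_+]\leq\cl{\varphi(a_\ell-\eps)_+}_S+[c].$$
\end{prop}

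\begin{proof}
Pick a kernel $k$ with $\norm{a-k^*k}<\eps/3$, of propagation less than $R$. Let $2\kappa$ be given by Lemma \ref{remainder} for $k$, $\eps/3$, and $c$. Let $\ell>2R+4$ satisfy
$$(1-\kappa)(1-(2R+4)/\ell)^d>1-2\kappa.$$
Pick $\theta\in\C_c((R,\ell-R)^d,[0,1])$ equal to $1$ on $[R+1,\ell-R-1]^d$. Define $h\in\C(Y)$ by $h(z+t)=\varphi(z)\theta(t)$ on $S+Q_\ell$, and $h=0$ elsewhere. Then $1-h$ satisfies the hypothesis of Lemma \ref{remainder}, so $k^*(1-h)k\leq x+\eps/3$ with $x\precsim c$.

The operator $\pi_z(k)^*\theta\pi_z(k)$ is supported in $Q_\ell$, so it is dominated by $(k^*k)_\ell(z)$. Since the cubes of the tower are disjoint,
$$k^*hk\leq P_S(\varphi(k^*k)_\ell)\leq P_S(\varphi(a_\ell-\eps)_+)+4\eps/3.$$
Hence $a\leq P_S(\varphi(a_\ell-\eps)_+)+x+2\eps$. Now use \eqref{cut} and Lemma \ref{periodize}(1).
\end{proof}

\section{The upper bound: $\rc\leq\frac12\mdim$}\label{sec-upper}

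\begin{lem}\label{model}
Let $a,b\in A_Y^+$ and $r\geq0$ satisfy $\dd_\mu(a)+r<\dd_\mu(b)$ for all $\mu$, and let $\eps>0$. There are $\delta,\eta>0$ with the following property. For all large $\ell$, there are a compact metrizable quotient $Z$ of $Y$ with $\dim Z\leq\Wid_\eta(Y,\rho_\ell)$, and positive matrices $\alpha,\beta$ over $\C(Z)$, such that
\begin{enumerate}
\item $\rank\alpha(z)+r\ell^d\leq\rank\beta(z)$ for $z\in Z$, and
\item $(a_\ell-\eps)_+\precsim(\alpha-\eps/4)_+$ and $\beta\precsim(b_\ell-\delta)_+$ in $\C(Y,\K)$.
\end{enumerate}
\end{lem}

\begin{proof}
There is $\delta>0$ such that, for all large $\ell$,
\begin{equation}\label{gap}
\rank(a_\ell(y)-\eps/4)_++r\ell^d\leq\rank(b_\ell(y)-3\delta)_+,\quad y\in Y.
\end{equation}
Otherwise \eqref{gap} fails along some $\delta_n\to0$, $\ell_n\to\infty$, and $y_n$. Pass to a subsequence along which the orbit averages converge to an invariant measure $\mu$. Lemma \ref{szego} gives $\dd_\mu((b-s)_+)\leq\dd_\mu(a)+r$ for all $s>0$, which is a contradiction.

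Put $\gamma=\min(\eps/4,\delta)$, and choose $\eta$ from \eqref{equi} for $a$ and $b$, with tolerance $\gamma/2$. Take a cover $\mathcal U$ realizing $\Wid_\eta(Y,\rho_\ell)$, a subordinate partition of unity $(\chi_U)$, and points $y_U\in U$. If $q\in\K$ is a large enough projection, then
$$\tilde a=\sum_U\chi_U\,qa_\ell(y_U)q\quad\text{and}\quad\tilde b=\sum_U\chi_U\,qb_\ell(y_U)q$$
are within $\gamma$ of $a_\ell$ and $b_\ell$. They factor through the image $Z$ of $Y$ in the nerve of $\mathcal U$. By \eqref{cut} and \eqref{gap}, the elements $\alpha=(\tilde a-\eps/2)_+$ and $\beta=(\tilde b-2\delta)_+$ satisfy (1) and (2).
\end{proof}

\begin{thm}\label{upper}
If $(X,\Real^d)$ is free and minimal, then $\rc(\C(X)\rtimes\Real^d)\leq\frac12\mdim(X,\Real^d)$.
\end{thm}

\begin{proof}
Let $\frac12\mdim(X,\Real^d)<r'<r$, and let $a,b\in A_X^+$ satisfy $\dd_\mu(a)+r<\dd_\mu(b)$ for all $\mu$.

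First, set aside a small part of $b$. By Glimm's lemma, the hereditary subalgebra of $(b-\norm b/2)_+$ contains arbitrarily many mutually orthogonal and equivalent positive elements of norm one. By Lemma \ref{szego}, it thus contains a positive $x$ of norm one with $\dd_\mu(x)<r-r'$ for all $\mu$. Put
$$f=\min(2x,1),\quad c=(x-1/2)_+\neq0,\quad b'=(1-f)b(1-f).$$
The elements $b',c\in\overline{bA_Xb}$ are orthogonal, so $[b']+[c]\leq[b]$. Since $b\leq2b'+2fbf$, one has $\dd_\mu(a)+r'<\dd_\mu(b')$ for all $\mu$.

Let $\eps>0$, and apply Lemma \ref{model} to $a$, $b'$, and $r'$. For large $\ell$ one has $\dim Z\leq2r'\ell^d$, so $\alpha\precsim\beta$ by Theorem \ref{quoted}(1). Hence $(a_\ell-\eps)_+\precsim(b'_\ell-\delta)_+$. Take $\kappa$ from Proposition \ref{cut-down} and $R$ from Lemma \ref{periodize}(3). For large $\ell$ there is an $(\ell,R,\kappa)$-tower $(S,\varphi)$, and
$$[(a-2\eps)_+]\leq\cl{\varphi(a_\ell-\eps)_+}_S+[c]\leq\cl{\varphi(b'_\ell-\delta)_+}_S+[c]\leq[b']+[c]\leq[b].$$
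Letting $\eps\to0$ gives $a\precsim b$.
\end{proof}

\section{The lower bound and the $\mathcal Z$-stability of $\C(X)\rtimes\Real^d$}\label{sec-lower}

The first step is comparison up to a small error.

\begin{lem}\label{generic}
Let $Z$ be a compact metrizable space of dimension at most $D$, and let $\alpha,\beta\in\mathrm M_n(\C(Z))^+$ satisfy $\rank\alpha(z)\leq\rank\beta(z)$ for all $z$. For each $\eps>0$, there is $e\in\mathrm M_n(\C(Z))^+$, of rank at most $\sqrt D$ everywhere, with $(\alpha-\eps)_+\precsim\beta\oplus e$.
\end{lem}

\begin{proof}
Given $z_0$, choose $s\in(0,\eps)$ below all positive eigenvalues of $\alpha(z_0)$ and $\beta(z_0)$. On a small closed neighbourhood of $z_0$, the projections $p=1_{(s,\infty)}(\alpha)$ and $q=1_{(s,\infty)}(\beta)$ are continuous, their ranges are trivial bundles, and $\rank p\leq\rank q$. Cover $Z$ by finitely many such neighbourhoods $Z_i$, with projections $p_i,q_i$.

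Put $j=\lfloor\sqrt D\rfloor+1$. Among matrices with at least as many rows as columns, those of nullity at least $j$ form an algebraic set of codimension at least $j^2>D$. Consider the set of $u\in\mathrm M_n(\C(Z))$ such that $q_iu$ has nullity less than $j$ on the range of $p_i$, at every point of $Z_i$. This set is open, and it is dense by general position and the Tietze theorem. Choose $u$ in all of these sets, and put
$$w=u^*\beta u+(\eps-\alpha)_+.$$
On $Z_i$, the kernel of $w$ lies in $\ker(q_iu)\cap\operatorname{ran}p_i$, so it has dimension less than $j$. By compactness, the $j$-th smallest eigenvalue of $w$ is bounded below by some $\gamma>0$. So $e=(\gamma-w)_+$ has rank less than $j$. Conjugating the inequality $\gamma\leq w+e$ by $x=(\alpha-\eps)_+$ gives $\gamma x^2\leq xu^*\beta ux+xex$.
\end{proof}

\begin{prop}\label{error}
Let $a,b,c\in A_Y^+$, where $c\neq0$ and $\dd_\mu(a)<\dd_\mu(b)$ for all $\mu$. Let $\eps>0$. There are $\eta,\kappa,R,C>0$ such that for every large $\ell$ there is $e\in\C(Y,\K)^+$, of rank at most $C\ell^{d/2}$, with the following property. If $(S,\varphi)$ is an $(\ell,R,\kappa)$-tower, and $\varpi:\supp\varphi\to Y$ is a continuous map with $\rho_\ell(z,\varpi(z))\leq\eta$ for all $z$, then
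$$[(a-4\eps)_+]\leq[b]+\cl{\varphi\cdot(e\circ\varpi)}_S+[c].$$
\end{prop}

\begin{proof}
Apply Lemma \ref{model} with $r=0$; the resulting spaces have dimension $O(\ell^d)$. Lemma \ref{generic} gives $e$ of rank $O(\ell^{d/2})$ with $(a_\ell-\eps)_+\precsim(b_\ell-\delta)_+\oplus e$. Choose $\eta$ from \eqref{equi} for $a$ and $b$, with tolerance $\min(\eps,\delta/2)$. Over $\supp\varphi$, one has
$$(a_\ell-2\eps)_+\precsim(a_\ell\circ\varpi-\eps)_+\precsim(b_\ell\circ\varpi-\delta)_+\oplus(e\circ\varpi)\precsim(b_\ell-\delta/2)_+\oplus(e\circ\varpi).$$
Multiply by $\varphi$. Then apply Proposition \ref{cut-down} with $2\eps$, which provides $\kappa$, and Lemma \ref{periodize}(3) with $\delta/2$, which provides $R$.
\end{proof}

Next, comparison in the crossed product is converted into comparison along lattices. Since $\eta$ does not depend on $\ell$, only a fixed number of positions of the lattice relative to a tower have to be considered, and the errors for all of them can be added up.

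\begin{prop}\label{lattice}
Let $(X,\Real^d)$ be free and minimal with $\rc(\C(X)\rtimes\Real^d)<r$. There is $\gamma>0$ with the following property. Suppose that $L\Int^d$ acts minimally on $X$, that $f\in\C(X,\K)^+$ has rank less than $\gamma L^d$ everywhere, and that $\eps>0$. Then, for all large $m$,
$$\bigoplus_{w\in\{0,\dots,m-1\}^d}(f(\cdot+Lw)-\eps)_+\precsim1_{\lfloor r(mL)^d\rfloor}\quad\text{in }\C(X,\K).$$
\end{prop}

\begin{proof}
Define $\gamma$ by $5\gamma=r-\rc(\C(X)\rtimes\Real^d)$. Let $\mathbb T=\Real^d/L\Int^d$, and give $Y=X\times\mathbb T$ the diagonal action and the maximum metric. This action is free and minimal, and $A_X\subseteq A_Y$. For $s>0$, let $g_s\in A_X^+$ be a Fourier multiplier, tensored with a rank-one projection, whose symbol is continuous, compactly supported, and non-zero on a set of volume $s$. Then $\pi_y(g_s)$ is independent of $y$, and $\dd_\mu(g_s)=s$ for all $\mu$.

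Regard $f$ as a function on the section $X_0=X\times\{0\}$, and put $a=\iota_{X_0}(f)\in A_Y$. We claim that
\begin{equation}\label{band}
a\precsim g_{r-\gamma}.
\end{equation}
By \eqref{rank-bound}, $\dd_\mu(a)<\gamma$. So Proposition \ref{error} applies in $Y$, with $b=c=g_\gamma$ and any tolerance $\eps'>0$. Let $\eta,\kappa,R,C$ be its constants, with $\kappa<1$. Choose disjoint open sets $T_1,\dots,T_n\subseteq\mathbb T$ of diameter at most $\eta$, points $\theta_i\in T_i$, and $\chi\in\C(\mathbb T,[0,1])$ which is supported in $\bigcup_iT_i$ and equals $1$ on an open set $T'$ of Haar measure greater than $1-\kappa/2$.

Take $\ell$ large, such that $s=\ell+R$ is not a rational multiple of $L$ and
$$(\ell/s)^d>1-\kappa/2,\quad nC\ell^{-d/2}\leq\gamma.$$
Let $e$ be the corresponding error. By uniform equidistribution, there is a grid $F=s\{0,\dots,N-1\}^d$ such that
$$|\{w\in F:\theta+w\in T'\}|>(1-\kappa/2)N^d,\quad\theta\in\mathbb T.$$
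Pick $\lambda<1$ with $(\lambda\ell/s)^d>1-\kappa/2$. Lemma \ref{voronoi}, applied to $X$, gives an $Ns$-separated section $S'$ and a compact $S_0'\subseteq S'$ of lower density at least $(\lambda/Ns)^d$. Put $S=S'+F$, and pick $\varphi\in\C_c(S,[0,1])$ equal to $1$ on $S_0'+F$. In any orbit of $Y$, the points of $S\times\mathbb T$ where $\varphi\otimes\chi=1$ have lower density at least $(1-\kappa/2)(\lambda/s)^d>(1-\kappa)\ell^{-d}$. Thus $(S\times\mathbb T,\varphi\otimes\chi)$ is an $(\ell,R,\kappa)$-tower in $Y$.

Put $\varpi(z,\theta)=(z,\theta_i)$ for $\theta\in T_i$, and $\bar e(z)=\sum_ie(z,\theta_i)$. Then $(\varphi\otimes\chi)(e\circ\varpi)\leq\varphi\bar e$. Since $\varphi\bar e$ does not depend on $\theta$, its image under $\iota_{S\times\mathbb T}$ is $E=\iota_S(\varphi\bar e)$, which belongs to $A_X$. By \eqref{rank-bound}, $\dd_\mu(E)\leq\gamma$. Hence
$$(a-4\eps')_+\precsim g_\gamma\oplus E\oplus g_\gamma\precsim g_{r-\gamma}.$$
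The second comparison takes place in $A_X$, where the rank gap is at least $r-4\gamma>\rc(\C(X)\rtimes\Real^d)$. This proves \eqref{band}.

Pick a kernel $k$, of propagation less than $R'$, with $\norm{a-k^*g_{r-\gamma}k}<\eps/2$. Pick $\delta>0$ with $\delta\norm k^2<\eps/2$. Now let $\ell=mL$, and let $G\in\K$ be the compression of $\pi_y(g_{r-\gamma})$ to $(-R',\ell+R')^d$. With $u(y)=\pi_y(k)1_{Q_\ell}$, one has $a_\ell\leq u^*(G-\delta)_+u+\eps$. So $(a_\ell-\eps)_+\precsim(G-\delta)_+$ in $\C(Y,\K)$. By Lemma \ref{szego}, the constant operator $(G-\delta)_+$ has rank at most $r\ell^d$ for large $m$. The restriction of $(a_\ell-\eps)_+$ to $X_0$ is the direct sum in the statement.
\end{proof}

The auxiliary homeomorphism runs through a lattice one dyadic cube at a time. Fix $L>0$ and put $q=2^d$. Choose a bijection $\zeta:\{0,\dots,q-1\}\to\{0,L\}^d$ with $\zeta(0)=0$, and extend it to non-negative integers through their base $q$ digits, by $\zeta(\sum_ki_kq^k)=\sum_k2^k\zeta(i_k)$. Then $\zeta$ maps $\{0,\dots,q^n-1\}$ onto $L\{0,\dots,2^n-1\}^d$, and
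\begin{equation}\label{digits}
\zeta(jq^n+i)=2^n\zeta(j)+\zeta(i),\quad0\leq i<q^n.
\end{equation}
Let $\Omega$ be the group of $q$-adic integers. Let $Z^*$ be the set of $(z,\omega)\in X^{\Int}\times\Omega$ such that, for all $n$ and $k$,
$$k+\omega\in q^n\Omega\quad\Longrightarrow\quad z_{k+i}=z_k+\zeta(i),\quad0\leq i<q^n.$$
This set is compact and invariant under $\sigma(z,\omega)=((z_{i+1})_i,\omega+1)$. Put $\xi(z,\omega)=z_0$. Call $[k,k+q^n)$ an $n$-block if $k+\omega\in q^n\Omega$. If $\omega\notin\Int$, the blocks containing $0$ exhaust $\Int$. By \eqref{digits}, $\xi$ then maps the fibre of $Z^*$ over $\omega$ homeomorphically onto $X$. In particular, $Z^*$ is non-empty.

\begin{lem}\label{auxiliary}
Suppose that every lattice $2^nL\Int^d$, $n\geq0$, acts minimally on $X$. Let $Z$ be a minimal subset of $Z^*$, and put $Z_n=\{(z,\omega)\in Z:\omega\in q^n\Omega\}$. Then $Z$ is infinite, each map $\xi:Z_n\to X$ has a continuous right inverse $s_n$, and
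$$\mdim(Z,\sigma)\geq L^d\mdim(X,\Real^d).$$
\end{lem}

\begin{proof}
The set $Z$ maps onto $\Omega$, so it is infinite. By \eqref{digits}, for $m\geq n$,
\begin{equation}\label{blocks}
\xi\circ\sigma^{jq^n}=\xi+2^n\zeta(j)\quad\text{on $Z_m$},\quad0\leq j<q^{m-n}.
\end{equation}
Thus the closed set $\xi(Z_n)$ contains arbitrarily large cubes of $2^nL\Int^d$-orbits. By minimality of the lattice action, $\xi(Z_n)=X$.

Let $(z,\omega)\in Z^*$ with $\omega\notin\Int$, and let $[k,k+q^m)$ be the $m$-block containing $0$. Pick $z'\in Z_m$ with $\xi(z')=z_k$. Then $\sigma^{-k}z'$ agrees with $z$ on this block, and with $\omega$ modulo $q^m$. Letting $m\to\infty$ shows that $(z,\omega)\in Z$. So the fibre over any $\omega\in q^n\Omega\setminus\Int$ provides $s_n$.

Let $\eta>0$. By uniform continuity there is $\eta'>0$, independent of $n$, such that $\rho_{2^nL}(x,x')\leq\eta$ whenever the orbits of $s_n(x)$ and $s_n(x')$ are $\eta'$-close at the times $0,\dots,q^n-1$. Pulling covers back by $s_n$, one sees that $\Wid_{\eta'}$ of $Z$ over these times is at least $\Wid_\eta(X,\rho_{2^nL})$. Divide by $q^n=(2^nL)^d/L^d$, and let $n\to\infty$ and then $\eta\to0$.
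\end{proof}

\begin{thm}\label{lower}
If $(X,\Real^d)$ is free and minimal, then $\rc(\C(X)\rtimes\Real^d)\geq\frac12\mdim(X,\Real^d)$.
\end{thm}

\begin{proof}
Suppose that $\rc(\C(X)\rtimes\Real^d)<r<\infty$, and take $\gamma$ from Proposition \ref{lattice}.

If a lattice does not act minimally, the translates of one of its minimal sets form a non-trivial torus factor of $X$. The dual lattice then contains a non-zero continuous eigenvalue. There are only countably many eigenvalues, so Lemma \ref{auxiliary} applies to all but countably many $L$. Take such an $L$ with $rL^d<1$. It is enough to show that
\begin{equation}\label{goal}
\rc(\C(Z)\rtimes_\sigma\Int)\leq1.
\end{equation}
Indeed, Theorem \ref{quoted}(2) and Lemma \ref{auxiliary} then give $L^d\mdim(X,\Real^d)\leq2$. Letting $L^d\to1/r$ yields $\mdim(X,\Real^d)\leq2r$.

Let $(Y,\Real)$ be the suspension of $(Z,\sigma)$ with roof $1$. It is free and minimal, and each $Z_n$ is a $q^n$-separated section. Put $p=\iota_Z(1_1)$. Under the standard isomorphism of $A_Y$ with the stabilization of $\C(Z)\rtimes\Int$, one has $pA_Yp=\C(Z)\rtimes\Int$, and each $\tau_\mu$ restricts to a tracial state. By Lemma \ref{periodize}(2), $[p]=\cl{1_{q^m}}_{Z_m}$. Choose $m_0$ with $rL^d+q^{-m_0}\leq1$, and put $c=\iota_{Z_{m_0}}(1_1)$.

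Let $a,b$ be positive matrices over $pA_Yp$ with $\dd_\tau(a)+1<\dd_\tau(b)$ for all tracial states $\tau$, and let $\eps>0$. Apply Proposition \ref{error}, in dimension one, to $a\oplus p$, $b$, and $c$. For $z\in Z_n$, the points $z$ and $s_n(\xi(z))$ have the same coordinates in $[0,q^n)$, and their images in $\Omega$ agree modulo $q^n$. Hence, after enlarging $R$, for all large $n$ and $\ell=q^n-2R$, the map
$$\varpi(z+R)=s_n(\xi(z))+R,\quad z\in Z_n,$$
moves points by at most $\eta$ in $\rho_\ell$. Also, $(Z_n+R,1)$ is an $(\ell,R,\kappa)$-tower for large $n$. Fix such an $n$ with $Cq^{n/2}<\gamma q^nL^d$, and put $f(x)=e(s_n(x)+R)$. Then
\begin{equation}\label{almost}
[(a\oplus p-4\eps)_+]\leq[b]+\cl{f\circ\xi}_{Z_n}+[c].
\end{equation}

The function $f\in\C(X,\K)^+$ has rank less than $\gamma(2^nL)^d$. Let $\eps'>0$. By Lemma \ref{periodize}(2), \eqref{blocks}, and Proposition \ref{lattice} for the lattice $2^nL\Int^d$, one has for large $m$
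$$\cl{(f\circ\xi-\eps')_+}_{Z_n}=\Big\langle\bigoplus_{0\leq j<q^{m-n}}\big(f(\xi+2^n\zeta(j))-\eps'\big)_+\Big\rangle_{Z_m}\leq\cl{1_{\lfloor rL^dq^m\rfloor}}_{Z_m}.$$
Since $[c]=\cl{1_{q^{m-m_0}}}_{Z_m}$, the choice of $m_0$ gives $\cl{(f\circ\xi-\eps')_+}_{Z_n}+[c]\leq[p]$. Letting $\eps'\to0$ and using \eqref{almost}, one obtains $[(a\oplus p-4\eps)_+]\leq[b]+[p]$. Thus $a\oplus p\precsim b\oplus p$, and $a\precsim b$ by Theorem \ref{quoted}(3). This proves \eqref{goal}.
\end{proof}

\begin{cor}\label{Z-stable}
Let $(X,\Real^d)$ be free and minimal, and put $A=\C(X)\rtimes\Real^d$. Then
$$\mdim(X,\Real^d)=0\iff A\otimes\mathcal Z\cong A\iff\dim_{\mathrm{nuc}}A<\infty.$$
These conditions hold if the action is uniquely ergodic or has finite topological entropy.
\end{cor}

\begin{proof}
By Theorems \ref{upper} and \ref{lower}, the mean dimension is zero exactly when $A$ has strict comparison. The equivalences follow from Theorem \ref{quoted}(4).

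By uniform continuity, the restriction of the action to $L\Int^d$ has mean dimension $L^d\mdim(X,\Real^d)$. Finite entropy passes to this restriction. Suppose instead that $\mu$ is the only invariant probability measure. Choose $L$ such that $L\Int^d$ acts ergodically on $(X,\mu)$; this excludes only countably many values. If $\nu$ is an $L\Int^d$-invariant probability measure, then $\mu$ is the average of its translates over $Q_L$, and so $\nu=\mu$ by extremality. Thus the restriction is uniquely ergodic. In either case, it has mean dimension zero by \cite{LW}.
\end{proof}

\end{document}
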